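\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{co}{Corollary}
\newtheorem{df}{Definition}
\newtheorem{pr}{Property}
\newcommand{\defeq}{\stackrel{\triangle}{=}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\Rd}{{\cal R}_{\rm d}}
\newcommand{\Rs}{{\cal R}_{\rm s}}
\newcommand{\RE}{R_{\rm e}}
\newcommand{\re}{r_{\rm e}}
\newcommand{\vep}{\varepsilon}
\newcommand{\tN}{\tilde N}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Capacity Results for Non-Degraded Gaussian\\
Relay Channels with Confidential Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Gaussian relay channel in which the relay reaches the
receiver over a separate link and must learn as little as possible about
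a private message. For nonsingular noise, the known inner and outer bounds
on the rate-equivocation region have been shown to meet only in degraded
and reversely degraded cases, where the relay adds nothing to the
equivocation. In this paper we derive a new outer bound and show that it
meets the compress-and-forward inner bound under an explicit condition on
the parameters. Every non-degraded channel satisfies the condition once
the capacity of the relay link exceeds a finite threshold, and some
satisfy it at every link capacity. When the relay is at least as noisy as
the receiver, we obtain the secrecy capacity and exact cross sections of
the deterministic and stochastic rate regions. For either order of the
noise levels we obtain the ordinary capacity. In particular, we determine
both capacities of Cover's symmetric Gaussian relay channel whenever the
signal-to-noise ratio is at least 0~dB and the link carries at least four
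bits per transmission.
\end{abstract}

\section{Introduction}

The information theoretic study of secrecy began with Shannon \cite{sh}
and was carried over to noisy channels by Wyner \cite{wy} and by
Csisz\'ar and K\"orner \cite{ck}. Oohama \cite{oh01}, \cite{oh} brought it
to the relay channel \cite{cg}. In his relay channel with confidential
messages (RCC), a common message goes to the relay and the receiver, and a
private message goes to the receiver and is hidden from the relay.

Oohama \cite{oh} gave inner and outer bounds on the rate regions for
deterministic and stochastic encoders. They agree for reversely degraded
channels, both discrete and Gaussian, and they show that degraded channels
allow no secrecy. Oohama and Watanabe \cite{ow} corrected the
deterministic results and added the semi-deterministic class. He and Yener
\cite{hy} solved the channel with orthogonal sender components. In none of
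these cases does relaying raise the secrecy capacity.

He and Yener also showed that relaying does help when the relay has its
own link to the receiver and uses compress-and-forward. For the Gaussian
channel of this type with independent noises (their Model~2) they found
upper and lower bounds with a gap between them. They closed the gap for a
class of channels with perfectly correlated noises, introduced by Cover
and Kim \cite{cki}, on which the two observations together reveal the
input exactly.

One obstacle to going further is that the rate region contains the
ordinary capacity of the same channel, which is known as the Gaussian
primitive relay channel. Cover \cite{co} asked how its capacity depends on
the link rate. Wu, Barnes, and \"Ozg\"ur \cite{wbo}, Liu and \"Ozg\"ur
\cite{lo}, and El~Gamal, Gohari, and Nair \cite{egn} improved on the
cut-set bound, but their bounds leave a gap to the compress-and-forward
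rate; see \cite{gdy} for a recent account. A general capacity formula
proposed in \cite{po} was refuted in \cite{shiu}.

In this paper we close the gap, with and without secrecy, on an explicit
open set of parameters. We keep the correlated noises of \cite{oh} and use
the separate relay link of \cite{hy}. The exact answer turns out to be the
outer bound of \cite{oh} minus a single term. The coding scheme combines
known methods \cite{ck}, \cite{cg}, \cite{hy}; the contribution is the
converse. For the variant in \cite[Sec.~V]{oh}, where the relay signal is
added to the direct signal, we obtain a new outer bound, but we do not
determine the rate region.

The converse moves the receiver continuously through a family of Gaussian
observations of the pair formed by the channel input and the relay's
observation. It ends at observations that make these two conditionally
independent. The path is chosen so that the one cross term we cannot
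control never appears. The idea of auxiliary receivers is due to Gohari
and Nair \cite{gn}, and the end points are variables of the kind used in
Wyner's common information \cite{wci}. Our analytic tools are the gradient
formula of Palomar and Verd\'u \cite{pv} and a form of the single crossing
property of the minimum mean square error (MMSE) \cite{gwsv}, \cite{bpps}.

\section{Relay Channels with Confidential Messages}

Logarithms are natural. We write
$C(x)\defeq\frac12\log(1+x)$ and $\ps ab\defeq(1/a+1/b)^{-1}$.

At the $i$th transmission the sender puts $X_i$ and the relay puts $S_i$
into the channel. The relay observes $Z_i$ and the receiver observes
$(Y_i,W_i)$, where
\[
Y_i=X_i+\xi_{1,i},\qquad Z_i=X_i+\xi_{2,i},\qquad W_i=S_i+\xi_{3,i}.
\]
The noises are zero mean, jointly Gaussian, and i.i.d.\ in $i$. The pair
$(\xi_1,\xi_2)$ has covariance matrix
\[
\Sigma=\begin{pmatrix}N_1&\rho\sqrt{N_1N_2}\\
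\rho\sqrt{N_1N_2}&N_2\end{pmatrix},\qquad |\rho|<1,
\]
and $\xi_3$ is independent of it with variance $N_3$. The inputs obey
${\bf E}\|X^n\|^2\le nP_1$ and ${\bf E}\|S^n\|^2\le nP_2$. The relay link
has capacity $C_0\defeq C(P_2/N_3)>0$. Theorems \ref{th:d}--\ref{th:c}
hold with the same proofs for a noiseless link of rate $C_0$.

The common message $M_n$ and the private message $K_n$ are independent and
uniform. The encoder maps them to $X^n$, either deterministically or
stochastically. The relay input $S_i$ is a function of $Z^{i-1}$. A
nonnegative triple $(R_0,R_1,\RE)$ is {\it achievable} if there is a
sequence of codes such that
\begin{itemize}
\item the rates of $M_n$ and $K_n$ tend to $R_0$ and $R_1$,
\item the receiver recovers $(K_n,M_n)$ and the relay recovers $M_n$ with
error probabilities tending to zero, and
\item $\liminf_{n}\frac1nH(K_n|Z^n)\ge\RE$.
\end{itemize}
Following \cite{oh}, we call the set of achievable triples the
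deterministic rate region $\Rd$ or the stochastic rate region $\Rs$,
according to the type of encoder. Both sets are closed.

The best linear combination of $Y$ and $Z$ has noise variance
\[
\tN\defeq\frac{(1-\rho^2)N_1N_2}{N_1+N_2-2\rho\sqrt{N_1N_2}}
\le\min\{N_1,N_2\}.
\]
The channel is {\it degraded} if $\tN=N_2$, that is,
$\rho=\sqrt{N_2/N_1}$. It is {\it reversely degraded} if $\tN=N_1$, that
is, $\rho=\sqrt{N_1/N_2}$.

\section{Main Results}

This section contains the three main theorems, whose proofs are in
Section VI. The parameter $p>0$ stands for the power spent on the private
message. Set
\[
\kappa\defeq\frac{p}{p+N_1}\cdot\frac{(\sqrt{N_1/N_2}-\rho)^2}{1-\rho^2},
\qquad v\defeq(1-\rho^2)N_2(1+\kappa),\qquad
\vep\defeq{\rm e}^{-2C_0},\qquad \eta\defeq\kappa\vep .
\]
For a Gaussian input of variance $p$, direct computation gives
\begin{equation}
\Var(X|YZ)=\ps p\tN,\qquad
\Var(X|Y)=\ps p{N_1}=(1+\kappa)\ps p\tN,\qquad \Var(Z|Y)=v.
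\label{eq:var}
\end{equation}
Define three rates by
\[
r_0(p)\defeq C\Big(\frac{P_1}{N_2}\Big)-C\Big(\frac p{N_2}\Big),\qquad
r_1(p)\defeq C\Big(\frac p\tN\Big)-C(\eta),\qquad
\re(p)\defeq r_1(p)-C\Big(\frac p{N_2}\Big).
\]
The equivocation bounds of \cite{oh} have the form of $\re(p)$, with
$r_1(p)$ replaced by $C(p/N_1)$ in the inner bound and by $C(p/\tN)$ in
the outer bound. These are the limits of $r_1(p)$ as $C_0\to0$ and
$C_0\to\infty$. Unless the channel is reversely degraded, $r_1(p)$ lies
strictly between them.

\begin{df}
A power $p>0$ is {\it admissible} if $\kappa=0$, or if there are
$\nu\in(0,N_2)$ and $\theta\in(0,\frac12]$ such that $N_2-\nu<v$ and
\begin{equation}
\Pi\defeq\frac{1/p+1/\tN}
{(1/p+1/\nu)\,(1+\eta)\,\big(1-\vep+\frac{\vep v}{N_2-\nu}\big)}
\;>\;\frac\eta\theta+\frac1{1-\theta}\Big(1+\frac\eta{2\theta^2}\Big).
\label{eq:adm}
\end{equation}
\end{df}

The admissible powers form an open set, which grows with $C_0$. The next
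property shows how widely the condition applies. It is proved in
Appendix A.

\begin{pr}\label{pr:adm}
The power $p$ is admissible in each of the following cases.
\begin{itemize}
\item[a)] The channel is not degraded, and $C_0$ exceeds a finite
threshold depending on $p$ and $\Sigma$.
\item[b)] $\rho=0$, $N_2\ge N_1$, $p\ge N_1$, and $C_0\ge4\log2$
(four bits).
\item[c)] $\rho=0$, $N_2\ge16N_1$, $p\ge8N_1$, and $C_0$ is arbitrary.
\item[d)] $N_2>N_1(2+N_1/p)$, $C_0$ is arbitrary, and $\rho$ lies in a
neighborhood of $\sqrt{N_1/N_2}$ that does not depend on $C_0$.
\end{itemize}
\end{pr}

\subsection{Deterministic Case}

\begin{Th}\label{th:d}
Let $N_1\le N_2$ and let $p\le P_1$ be admissible. A nonnegative triple
$(R_0,r_1(p),\RE)$ belongs to $\Rd$ if and only if
\[
R_0\le r_0(p),\qquad \RE\le\re(p).
\]
\end{Th}

\subsection{Stochastic Case}

\begin{Th}\label{th:s}
Let $N_1\le N_2$ and let $p\le P_1$ be admissible. A nonnegative triple
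$(r_0(p),R_1,\RE)$ belongs to $\Rs$ if and only if
\[
R_1\le r_1(p),\qquad \RE\le\min\{R_1,\re(p)\}.
\]
\end{Th}

On a reversely degraded channel $\kappa=0$, every power is admissible, and
we recover the formulas of \cite{oh}, \cite{ow}. For independent noises
with $N_1\le\min\{N_2,P_1\}$ and a link of at least four bits,
Theorem~\ref{th:s} describes all of $\Rs$ in the range
$0\le R_0\le r_0(N_1)$. This omits at most the top half bit of the
possible common rates.

\subsection{Arbitrary Noise Levels}

\begin{Th}\label{th:c}
Let $N_1$ and $N_2$ be arbitrary.
\begin{itemize}
\item[a)] If $P_1$ is admissible, the largest $R_1$ in $\Rd$ and in $\Rs$
is $r_1(P_1)$. Hence the capacity of the relay channel is
\[
C(P_1/\tN)-C(\kappa\,{\rm e}^{-2C_0}),
\]
with $\kappa$ evaluated at $p=P_1$.
\item[b)] If the channel is not degraded and $C_0$ is sufficiently large,
the largest $\RE$ in $\Rd$ is $\re(P_1)$.
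\end{itemize}
\end{Th}

By Property \ref{pr:adm}a), compress-and-forward with Gaussian codebooks
is therefore exactly optimal on every non-degraded channel of our class,
from some finite link rate on.

\section{Secrecy Capacities of the RCC}

The secrecy capacity is
$C_{\rm ss}\defeq\max\{R_1:(0,R_1,R_1)\in\Rs\}$. Putting $\RE=R_1$ in
Theorem~\ref{th:s} gives the following.

\begin{co}\label{co:s}
Let $N_1\le N_2$ and let $p\le P_1$ be admissible. At common rate
$r_0(p)$, the largest $R_1$ achievable with $\RE=R_1$ is $\re(p)$. In
particular, if $P_1$ is admissible, then
\[
C_{\rm ss}=C(P_1/\tN)-C(P_1/N_2)-C(\kappa\,{\rm e}^{-2C_0}).
\]
\end{co}

For the symmetric channel studied in \cite{wbo},
Property \ref{pr:adm}b) yields closed forms.

\begin{co}
Let $N_1=N_2=1$, $\rho=0$, $P_1\ge1$, and $C_0\ge4\log2$. Then
\[
C_{\rm ss}=\frac12\log\frac{1+2P_1}{1+P_1+P_1{\rm e}^{-2C_0}},
\]
and the capacity without secrecy is $C(P_1)+C_{\rm ss}$.
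\end{co}

Some restriction on the parameters is necessary. On the symmetric channel,
$\re(P_1)=\frac{\kappa}{1+\kappa}C_0+O(C_0^2)$ as $C_0\to0$, and $\kappa$
increases strictly with the power. For small $C_0$ the sender thus beats
$\re(P_1)$ by using power $2P_1$ half of the time, while the relay uses
its link all of the time. We do not claim that (\ref{eq:adm}) is the
weakest possible condition.

\section{Gaussian Relay Channels with Superposed Signals}

In the Gaussian RCC of \cite[Sec.~V]{oh}, the receiver observes only
$X_i+S_i+\xi_{1,i}$. Choose $0<N_3<(1-\rho^2)N_1$ and set
$\Sigma'\defeq\Sigma-\diag(N_3,0)$. In the channel of Section II with
parameters $(\Sigma',N_3)$, the receiver can reproduce this observation as
$Y_i+W_i$. Thus the converse parts of Theorems \ref{th:d}--\ref{th:c},
taken with these parameters, also bound the superposed channel. With
Property \ref{pr:adm}c) we obtain, for example, the following.

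\begin{co}
If $\rho=0$, $N_2\ge16N_1$, and $P_1\ge8N_1$, the secrecy capacity of the
superposed channel is at most
\[
\inf_{0<N_3<N_1}\left\{
C\Big(\frac{P_1}{N_1-N_3}+\frac{P_1}{N_2}\Big)-C\Big(\frac{P_1}{N_2}\Big)
-C\Big(\frac{\ps{P_1}{N_1-N_3}}{N_2}\cdot\frac{N_3}{P_2+N_3}\Big)\right\}.
\]
\end{co}

The choice $N_3=\sqrt{N_1P_2}$ shows that this bound tends to the
achievable rate $C(P_1/N_1)-C(P_1/N_2)$ as $P_2\to0$. The upper bound
$C(P_1/\tN)-C(P_1/N_2)$ of \cite{oh} does not depend on $P_2$, so the new
bound is strictly smaller for small $P_2$.

\section{Proofs of the Theorems}

We treat achievability in the first subsection and the converses in the
second. The third proves the inequality on which the converses rest. We
write $M,K$ for $M_n,K_n$. The letter $G$ denotes an array of i.i.d.\
standard Gaussian variables, independent of everything else.

\subsection{Derivations of the Inner Bounds}

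\begin{lm}\label{lm:in}
Let $0<p\le P_1$, and assume $N_1\le N_2$ or $p=P_1$. A nonnegative triple
with $R_0\le r_0(p)$ and $R_1\le r_1(p)$ belongs to $\Rd$ if
$\RE\le R_1-C(p/N_2)$, and to $\Rs$ if $\RE\le\min\{R_1,\re(p)\}$.
\end{lm}

\begin{IEEEproof}
Let $X=U+\tilde X$, where $U$ and $\tilde X$ are independent zero mean
Gaussian variables of variances $P_1-p$ and $p$. Then (\ref{eq:var}) holds
conditionally on $U$.

We use the Gaussian Wyner--Ziv theorem \cite{wz}: if a source has
conditional variance $v$ given jointly Gaussian side information at the
decoder, every mean square error above $v{\rm e}^{-2R}$ is attainable at
rate $R$. So for $\delta>0$ there are $m$ and a map $\phi$ with fewer than
${\rm e}^{mC_0}$ values such that $Z^m$ can be estimated from
$(U^m,Y^m,\phi(Z^m))$ with error at most $v(\vep+\delta)$ per letter.

Write $X$ as the sum of $\beta Z$, a linear function of $(U,Y)$, and a
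term of variance $\ps p\tN$ independent of $(U,Y,Z)$. By (\ref{eq:var}),
$\beta^2v=\kappa\ps p\tN$. The same data therefore estimate $X^m$ with
error at most $\ps p\tN(1+\eta+\kappa\delta)$ per letter, and the maximum
entropy bound gives
\[
\tfrac1mI(X^m;Y^m\phi(Z^m)|U^m)\ge r_1(p)-\kappa\delta/2 .
\]

On the memoryless broadcast channel from $X^m$ to $(Y^m,\phi(Z^m))$ and
$Z^m$, we use the superposition code of \cite{ck}. Its codewords are
$u^n(M)+\tilde x^n(M,K,L)$, with entries drawn independently from the laws
of $U$ and $\tilde X$. Here $L$ is a uniform dummy index of rate $R'$. By
the packing lemma \cite[Ch.~3 and 5]{ek}, the following decoding steps have
vanishing average error probability.
\begin{itemize}
\item Both terminals find $M$ if $R_0<r_0(p)$, because
$r_0(p)=I(U;Z)\le I(U;Y)$. For $p=P_1$ there is no common message.
\item The receiver then finds $(K,L)$ if $R_1+R'<r_1(p)-\kappa\delta/2$.
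\item $L$ can be found from $(M,K,Z^n)$ if $R'<C(p/N_2)$.
\end{itemize}
We may run the construction with slightly smaller variances, at an
arbitrarily small loss in rate. Some codebook then has vanishing errors,
average power at most $P_1$, and average power of $\tilde x^n$ at most $p$.
For this codebook $I(X^n;Z^n|M)\le nC(p/N_2)$, and Fano's inequality gives
\[
H(K|Z^n)\ge H(KL)-I(X^n;Z^n|M)-H(L|MKZ^n)
\ge n[R_1+R'-C(p/N_2)]-o(n).
\]
With $R'=0$ the encoder is deterministic. For the stochastic claim, let
$R'$ approach $\min\{r_1(p)-R_1,C(p/N_2)\}$.

Finally, repeat the code with independent messages over many blocks. The
relay sends the values of $\phi$ for each block during the next one, with
a channel code of rate below $C_0$. Since $Z$ does not depend on $S$, the
equivocations of the blocks add. Let the number of blocks grow slowly with
$n$, and then let $\delta\to0$.
\end{IEEEproof}

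Lemma \ref{lm:in} contains the direct parts of all three theorems.

\subsection{Derivations of the Outer Bounds}

Fix a code of length $n$. About the relay we use only that
\begin{equation}
W^n\to Z^n\to MKX^nY^n\ \text{ is a Markov chain},\qquad
I(W^n;Z^n)\le I(W^n;S^n)\le nC_0 .
\label{eq:relay}
\end{equation}
Set
\[
I_n\defeq\tfrac1nI(X^n;Y^nW^n|M),\qquad
J_n(N)\defeq\tfrac1nI(X^n;X^n+\sqrt NG|M),\qquad
N_*\defeq\max\{N_1,N_2\}.
\]
The next lemma is the core of the paper. Its proof is in Section VI-C.

\begin{lm}\label{lm:key}
Let $p$ be admissible and suppose that $J_n(N_*)\le C(p/N_*)$. Then
\begin{equation}
I_n-r_1(p)\le J_n(N)-C(p/N)
\label{eq:key}
\end{equation}
holds for $N=N_*$. It also holds for $N=N_2$ if the number $\nu$ in
Definition 1 can be chosen so that
\begin{equation}
\eta\ps p{N_1}+\ps p\nu\le(1+\eta)\ps p{N_2}.
\label{eq:extra}
\end{equation}
\end{lm}

Consider codes achieving $(R_0,R_1,\RE)$. We have
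$I(M;Z^n)=I(X^n;Z^n)-nJ_n(N_2)$ and
$H(K|Z^n)\le H(K)-I(K;Z^n|M)+H(M|Z^n)$. Fano's inequality and the power
constraint therefore give
\begin{align}
R_0&\le C(P_1/N_2)-J_n(N_2)+o(1),\label{eq:f0}\\
R_1&\le\tfrac1nI(K;Y^nW^n|M)+o(1)\le I_n+o(1),\label{eq:f1}\\
\RE&\le R_1-\tfrac1nI(K;Z^n|M)+o(1).\label{eq:fe}
\end{align}
For a deterministic encoder, $I(K;Z^n|M)=nJ_n(N_2)$.

\begin{IEEEproof}[Proof of Theorem \ref{th:d}]
Here $N_*=N_2$. For each $n$, either $J_n(N_2)>C(p/N_2)$, or
Lemma \ref{lm:key} gives $J_n(N_2)\ge C(p/N_2)+I_n-r_1(p)$. Since
$R_1=r_1(p)$, (\ref{eq:f1}) implies $\liminf J_n(N_2)\ge C(p/N_2)$.
Substitution in (\ref{eq:f0}) and (\ref{eq:fe}) gives the two bounds.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{th:s}]
Since $KM\to X^n\to Y^nZ^nW^n$ is a Markov chain,
\[
I(K;Y^nW^n|M)-I(K;Z^n|M)
=n[I_n-J_n(N_2)]-[I(X^n;Y^nW^n|KM)-I(X^n;Z^n|KM)].
\]
The last bracket is nonnegative, because $N_1\le N_2$ makes the channel
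to $Z$ a stochastically degraded version of the channel to $Y$. Hence
$\RE\le I_n-J_n(N_2)+o(1)$. Also $\RE\le R_1$ by (\ref{eq:fe}).

With $R_0=r_0(p)$, (\ref{eq:f0}) gives $\limsup J_n(N_2)\le C(p/N_2)$.
Every $p'$ slightly larger than $p$ is admissible and satisfies the
hypothesis of Lemma \ref{lm:key} for large $n$. For such $n$ we get
$I_n\le r_1(p')$ and $I_n-J_n(N_2)\le\re(p')$. Let $n\to\infty$ and then
$p'\to p$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{th:c}]
For $p=P_1$ the hypothesis of Lemma \ref{lm:key} follows from the power
constraint. Thus $I_n\le r_1(P_1)$, and (\ref{eq:f1}) proves a). For b),
fix $\nu<N_2$ as in the proof of Property \ref{pr:adm}a). As
$C_0\to\infty$ we have $\eta\to0$, so eventually (\ref{eq:extra}) holds
and $\re(P_1)>0$. For deterministic encoders it follows that
$\RE\le I_n-J_n(N_2)+o(1)\le\re(P_1)+o(1)$.
\end{IEEEproof}

\subsection{Proof of Lemma \ref{lm:key}}

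We begin with a general lemma. Let $T$ be a random $k\times n$ matrix with
finite second moments and let $V$ be any random variable. For a $k\times k$
matrix $\Lambda\succeq0$, set
\[
O_\Lambda\defeq\Lambda^{1/2}T+G,\qquad
\hat T\defeq{\bf E}[T|V,O_\Lambda],\qquad
\sE(\Lambda)\defeq\tfrac1n{\bf E}\big[(T-\hat T)(T-\hat T)^\top\big].
\]

\begin{lm}\label{lm:mono}
Fix $\Omega\succ0$. For $0\prec A\preceq\Omega^{-1}$ put
$\Lambda=A^{-1}-\Omega$. The function
$A\mapsto\frac2nI(T;O_\Lambda|V)+\log\det A$ is locally Lipschitz. For
$A\prec\Omega^{-1}$ it has the differential $\tr(\Delta(A)\,{\rm d}A)$,
where
\[
\Delta(A)\defeq A^{-1}-A^{-1}\sE(\Lambda)A^{-1}.
\]
Moreover, $A'\preceq A$ implies $\Delta(A')\succeq\Delta(A)$. In
particular, the function is concave when $k=1$.
\end{lm}

Lemma \ref{lm:mono} is proved in Appendix B.

We compare the code with a {\it reference model}. In it, $X$ is Gaussian
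with variance $p$, and $\hat Z$ is $Z$ plus independent Gaussian noise of
variance $q\defeq v\vep/(1-\vep)$. The inverse covariance matrix of
$(X,Z)$ given $\hat Z$ is
\[
\Omega\defeq\begin{pmatrix}1/p+1/N_2&-1/N_2\\-1/N_2&1/N_2+1/q\end{pmatrix}.
\]
We write $[x,z,c]$ for the symmetric $2\times2$ matrix with diagonal
$(x,z)$ and off-diagonal entry $c$.

Return to the code, and let $T$ have rows $X^n$ and $Z^n$. With
$\Lambda=A^{-1}-\Omega$ and $\bar z\defeq\ps{N_2}q$, define
\begin{align*}
\Psi(A)&\defeq\tfrac2nI(T;W^nO_\Lambda|M)-\log\frac{pN_2}{\det A},
&&0\prec A\preceq\Omega^{-1},\\
f(x)&\defeq\tfrac2nI\big(X^n;\sqrt{1/x-1/p}\,X^n+G\,\big|M\big)
-\log\frac px,&&0<x\le p,\\
g(z)&\defeq\tfrac2nI\big(Z^n;W^n,\sqrt{1/z-1/\bar z}\,Z^n+G\,\big|MX^n\big)
-\log\frac{N_2}z,&&0<z\le\bar z .
\end{align*}
These functions measure the departure of the code from the reference
model, in which all three vanish when $\hat Z$ replaces $W$. Up to finite
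additive constants they are of the form in Lemma \ref{lm:mono}, with
$V=MW^n$, $M$, and $MW^nX^n$, respectively. So $f$ and $g$ are concave,
and continuously differentiable inside their domains. From now on $\Delta$
is the gradient of $\Psi$.

Dropping $W^n$ from the definition of $g$ gives $g(z)\ge\log(1-z/q)$.
Hence
\begin{equation}
\liminf_{z\to0}g(z)\ge0 .
\label{eq:g0}
\end{equation}
Note also that $f(\ps pN)=2[J_n(N)-C(p/N)]$. Put $x_*\defeq\ps p{N_*}$.
The hypothesis of Lemma \ref{lm:key} says $f(x_*)\le0=f(p)$, so concavity
gives
\begin{equation}
f'(x)\ge0\qquad\text{for }0<x\le x_* .
\label{eq:fmono}
\end{equation}
If $\kappa=0$, the channel is reversely degraded. Then $N_*=N_2$,
$I_n=J_n(N_1)$, and $r_1(p)=C(p/N_1)$, so (\ref{eq:key}) follows from
(\ref{eq:fmono}). We assume $\kappa>0$ in the rest of the proof.

The next lemma, proved in Appendix C, relates $\Psi$ to $f$ and $g$.

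\begin{lm}\label{lm:str}
Let $A=[x,z,c]$ with $0\prec A\preceq\Omega^{-1}$. In b)--d) assume
$A\prec\Omega^{-1}$.
\begin{itemize}
\item[a)] $\Psi(A)=\frac2nI(X^n;W^nO_\Lambda|M)-\log(p/x)+g(z-c^2/x)$.
\item[b)] If $c=0$, then $\Psi(A)=f(x)+g(z)$ and
$\Delta(A)=\diag(f'(x),g'(z))$.
\item[c)] $\Delta_{22}(A)\le g'(z-c^2/x)$.
\item[d)] We have $z<q$. The function $\chi(A)\defeq x+c^2/(q-z)$ is
convex and nondecreasing in the matrix order. If $\chi(A)\le x_*$, then
$\Delta_{11}(A)\ge0$.
\end{itemize}
\end{lm}

\underline{\bf Step 1: The actual receiver.}
Put $\gamma=\rho\sqrt{N_1/N_2}$. Then $Y^n$ equals
$(1-\gamma)X^n+\gamma Z^n$ plus white Gaussian noise of variance
$(1-\rho^2)N_1$, independent of $(M,T,W^n)$. So $Y^n$ is equivalent to
$O_\Lambda$ for a matrix $\Lambda$ of rank one. Let $A_0=[x_0,z_0,c]$ be
the corresponding matrix $(\Omega+\Lambda)^{-1}$. It is the covariance of
$(X,Z)$ given $(Y,\hat Z)$ in the reference model. This value of $c$ stays
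fixed through Step 4.

Set $\lambda\defeq c^2/(x_0z_0)$. Computing conditional variances with
(\ref{eq:var}), we find
\[
z_0=\ps vq=v\vep,\qquad (1-\lambda)z_0=\ps{(1-\rho^2)N_2}q,\qquad
(1-\lambda)x_0=\ps p\tN .
\]
It follows that
\begin{equation}
\frac1{1-\lambda}=1+\eta,\qquad \log\frac p{x_0}=2r_1(p),\qquad
\det A_0=\ps p{N_1}(1-\rho^2)N_2\vep,\qquad \chi(A_0)=\ps p{N_1}.
\label{eq:ref}
\end{equation}
Lemma \ref{lm:str}a) now reads
\begin{equation}
2[I_n-r_1(p)]=\Psi(A_0)-g((1-\lambda)z_0).
\label{eq:id}
\end{equation}
By the chain rule and (\ref{eq:relay}),
\begin{align*}
I(T;Y^nW^n|M)&=I(X^n;Y^n|M)+I(Z^n;Y^n|MX^n)+I(T;W^n|MY^n)\\
&\le nJ_n(N_1)-\tfrac n2\log(1-\rho^2)+nC_0 .
\end{align*}
With the value of $\det A_0$ in (\ref{eq:ref}), this becomes
\begin{equation}
\Psi(A_0)\le f(\ps p{N_1}).
\label{eq:b1}
\end{equation}
The next three steps produce a second bound on $\Psi(A_0)$.

\underline{\bf Step 2: Choice of the auxiliary receivers.}
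Take $\nu$ and $\theta$ from Definition 1. For
$D=\diag(\ps p\nu,\ps q{N_2-\nu})$ we have
\[
D^{-1}-\Omega=\frac1{N_2}\Big[\frac{N_2-\nu}\nu,\ \frac\nu{N_2-\nu},\ 1\Big]
\succeq0,\qquad \frac{\det D}{x_0z_0}=\Pi .
\]
Choose $x_+<\ps p\nu$ and $z_+<\ps q{N_2-\nu}$ so close to these values
that (\ref{eq:adm}) still holds with $x_+z_+/(x_0z_0)$ in place of $\Pi$.
Then $\diag(x_+,z_+)\prec\Omega^{-1}$ and $x_+<x_*$. Also $z_+<z_0$,
because $N_2-\nu<v$. Set
\[
x_1\defeq(1-\theta)x_+,\qquad d\defeq\frac{c^2}{\theta x_+},\qquad
z_1\defeq z_+-d,\qquad A_1\defeq[x_1,z_1,c].
\]
The matrix $H\defeq[\theta x_+,d,-c]$ is positive semidefinite and
$A_1+H=\diag(x_+,z_+)$. Since $\lambda\le\eta$, the choice of $x_+,z_+$
gives
\begin{equation}
x_1z_1=(1-\theta)\Big(x_+z_+-\frac\lambda\theta x_0z_0\Big)
>\Big(1+\frac\eta{2\theta^2}\Big)x_0z_0 .
\label{eq:prod}
\end{equation}
In particular, $0\prec A_1\prec\Omega^{-1}$, $z_1<z_0$, and $x_1>x_0$.

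\underline{\bf Step 3: From $A_0$ to $A_1$.}
Let $A=[x,z,c]$ run over the open segment from $A_0$ to $A_1$. On it
$A\prec\Omega^{-1}$. The off-diagonal entry is constant, so $\Delta_{12}$
does not enter the derivative of $\Psi$.

We have $\chi(A_0)\le x_*$ and $\chi(A_1)\le x_+<x_*$. By
Lemma \ref{lm:str}d), $\Delta_{11}\ge0$ on the segment. The product $xz$
is concave along the segment, since one factor increases and the other
decreases. So (\ref{eq:prod}) implies $xz\ge x_0z_0$, which means
$z-c^2/x\ge(1-\lambda)z$. By Lemma \ref{lm:str}c) and concavity of $g$,
$\Delta_{22}\le g'((1-\lambda)z)$. Integrating, and writing
$b\defeq(1-\lambda)z_1$, we obtain
\begin{equation}
\Psi(A_0)-\Psi(A_1)\le\int_{z_1}^{z_0}g'((1-\lambda)z)\,{\rm d}z
=(1+\eta)\big[g((1-\lambda)z_0)-g(b)\big].
\label{eq:leg1}
\end{equation}

\underline{\bf Step 4: From $A_1$ to diagonal matrices.}
We claim that
\begin{equation}
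\Psi(A_1)\le f(x_+)+(1+\eta)g(b).
\label{eq:leg2}
\end{equation}
Set $w\defeq c^2/x_1$, $h\defeq d+w=w/\theta$, and
$a\defeq h^2/(2w)=w/(2\theta^2)$. Since $\theta\le\frac12$, we have
$a\ge h$. Multiplying (\ref{eq:prod}) by $(1-\lambda)/x_1$ gives
\begin{equation}
b>a+w/\eta .
\label{eq:room}
\end{equation}

Fix $y\in(a,b)$ and put $A_y\defeq[x_1,y-d,c]$. Because $w<y-d<z_1$, we
have $0\prec A_y\preceq A_1$. Integration of Lemma \ref{lm:str}c) in the
second diagonal entry gives
\[
\Psi(A_1)-\Psi(A_y)\le g(z_1-w)-g(y-h).
\]
Next, $D_y\defeq A_y+H=\diag(x_+,y)\prec\Omega^{-1}$. By
Lemma \ref{lm:mono}, $\Delta\succeq\Delta(D_y)$ on the segment from $A_y$
to $D_y$. Using Lemma \ref{lm:str}b) and (\ref{eq:fmono}), we get
\[
f(x_+)+g(y)-\Psi(A_y)\ge\tr(\Delta(D_y)H)
=\theta x_+f'(x_+)+d\,g'(y)\ge d\,g'(y).
\]
Let $\bar g(z)\defeq g(z)-g'(b)z$. The last two displays and the identity
$h-d=w$ yield
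\begin{equation}
\Psi(A_1)\le f(x_+)+g'(b)z_1+\bar g(z_1-w)
+\big[\bar g(y)-\bar g(y-h)-d\,\bar g'(y)\big].
\label{eq:y}
\end{equation}

We average this over $y$. The function $\bar g$ is concave and has its
maximum at $b$. By (\ref{eq:g0}), $\bar g(b)\ge0$ and
$\bar g(z)\ge(z/a)\bar g(a)$ for $0<z\le a$. Therefore
\[
\int_{b-h}^b\bar g\le h\,\bar g(b),\qquad
\int_{a-h}^a\bar g\ge\Big(h-\frac{h^2}{2a}\Big)\bar g(a)=d\,\bar g(a).
\]
The integral over $(a,b)$ of the bracket in (\ref{eq:y}) is thus
\[
\int_{b-h}^b\bar g-\int_{a-h}^a\bar g-d\,\bar g(b)+d\,\bar g(a)
\le w\,\bar g(b).
\]
By (\ref{eq:room}), the average of the bracket is at most
$\eta\,\bar g(b)$. Since $\bar g(z_1-w)\le\bar g(b)$ and $z_1=(1+\eta)b$,
(\ref{eq:y}) gives
$\Psi(A_1)\le f(x_+)+(1+\eta)[g'(b)b+\bar g(b)]$. This is
(\ref{eq:leg2}).

\underline{\bf Step 5: Conclusion.}
The sum of (\ref{eq:leg1}) and (\ref{eq:leg2}) is
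\begin{equation}
\Psi(A_0)\le f(x_+)+\frac1{1-\lambda}\,g((1-\lambda)z_0).
\label{eq:b2}
\end{equation}
Weight (\ref{eq:b1}) by $\lambda$ and (\ref{eq:b2}) by $1-\lambda$, and
insert the sum in (\ref{eq:id}). The function $g$ cancels, and with it all
dependence of the bound on the relay:
\[
2[I_n-r_1(p)]\le\lambda f(\ps p{N_1})+(1-\lambda)f(x_+)\le f(\bar x),
\qquad \bar x\defeq\lambda\ps p{N_1}+(1-\lambda)x_+ .
\]
We always have $\bar x\le x_*$, and under (\ref{eq:extra}) we have
$\bar x\le\ps p{N_2}\le x_*$. Both assertions of Lemma \ref{lm:key} now
follow from (\ref{eq:fmono}). \hfill$\blacksquare$

\appendices

\section{Proof of Property \ref{pr:adm}}

When $N_2-\nu<v$, the left side of (\ref{eq:adm}) is nonincreasing in
$\vep$ and the right side is nondecreasing. It is enough to check the
largest $\vep$ in each case.

a) Here $\tN<N_2$. Fix $\nu$ with $\max\{\tN,N_2-v\}<\nu<N_2$. As
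$\vep\to0$, $\Pi$ tends to $(1/p+1/\tN)/(1/p+1/\nu)>1$, and the right side
of (\ref{eq:adm}) tends to $1/(1-\theta)$. Take $\theta$ small.

b) For $\rho=0$ we have $1/\tN=1/N_1+1/N_2$, $\kappa\le N_1/N_2$, and
$N_2<v\le N_1+N_2$. Take $\nu=7N_2/8$ and $\theta=1/6$. Since
$2/p+3/N_2\le5/N_1$, we have $(1/p+1/\tN)/(1/p+1/\nu)\ge7/5$. Also
$v/(N_2-\nu)\le16$ and $\eta\le\vep\le1/256$. Hence
\[
\Pi\ge\frac75\cdot\frac{256}{257}\cdot\frac{256}{271}>1.31>
\frac6{256}+\frac65\Big(1+\frac{18}{256}\Big).
\]

c) At $\vep=1$, (\ref{eq:var}) gives
\begin{equation}
\Pi=\frac{1/p+1/N_1}{1/p+1/\nu}\cdot\frac{N_2-\nu}v .
\label{eq:one}
\end{equation}
Take $\nu=6N_1$ and $\theta=1/3$. Then $\eta\le1/16$ and
$\Pi\ge\frac{27}7\cdot\frac{10}{17}>2.2>\frac3{16}+\frac32(1+\frac9{32})$.

d) At $\rho=\sqrt{N_1/N_2}$ we have $\kappa=0$ and $v=N_2-N_1$. The
expression (\ref{eq:one}) then equals $1$ at $\nu=N_1$, where its
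derivative in $\nu$ is $\frac p{N_1(p+N_1)}-\frac1{N_2-N_1}>0$. So both
strict inequalities in Definition 1 hold at $\vep=1$ for some $\nu$
slightly above $N_1$ and some small $\theta$. By continuity they persist
for nearby $\rho$. \hfill$\blacksquare$

\section{Proof of Lemma \ref{lm:mono}}

Put $F(\Lambda)=\frac2nI(T;O_\Lambda|V)$. For $H\succeq0$, observing
$O_{\Lambda+H}$ is equivalent to observing $O_\Lambda$ together with
$O_H=H^{1/2}T+G'$, where $G'$ is independent noise. Hence
\[
0\le F(\Lambda+H)-F(\Lambda)\le F(H)\le\tfrac1n{\bf E}\tr(HTT^\top).
\]
Any two matrices $\Lambda,\Lambda'\succeq0$ lie below
$\Lambda+\|\Lambda-\Lambda'\|I$, so $F$ is Lipschitz.

The gradient formula of \cite{pv}, in its real form, states the following.
For a random vector $t$ with finite second moments, the gradient of
$I(t;Qt+G)$ with respect to the matrix $Q$ is $Q$ times the error
covariance of ${\bf E}[t|Qt+G]$. Apply this to the stacked columns of $T$,
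with $Q=I_n\otimes\Lambda^{1/2}$, for each value of $V$. The Lipschitz
bound permits averaging over $V$, and we get
${\rm d}F=\tr(\sE(\Lambda)\,{\rm d}\Lambda)$ for $\Lambda\succ0$. The
formula for $\Delta$ follows from
${\rm d}\Lambda=-A^{-1}({\rm d}A)A^{-1}$.

Now let $A'\preceq A$ and $H=A'^{-1}-A^{-1}\succeq0$. The estimate
$\hat T+A'(H^{1/2}O_H-H\hat T)$ of $T$ has the error
$A'A^{-1}(T-\hat T)-A'H^{1/2}G'$, whose two terms are independent. The
conditional mean does at least as well, so
\[
\sE(\Lambda+H)\preceq A'A^{-1}\sE(\Lambda)A^{-1}A'+A'HA'.
\]
Multiplying on both sides by $A'^{-1}$ gives
$\Delta(A')\succeq\Delta(A)$. \hfill$\blacksquare$

\section{Proof of Lemma \ref{lm:str}}

a) Given $X^n$, the observation $O_\Lambda$ is equivalent to
$\sqrt{\Lambda_{22}}Z^n+G$, and $\Lambda_{22}=(z-c^2/x)^{-1}-1/\bar z$.
The claim follows from $\det A=x(z-c^2/x)$ and the chain rule
\[
I(T;W^nO_\Lambda|M)=I(X^n;W^nO_\Lambda|M)+I(Z^n;W^nO_\Lambda|MX^n).
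\]

b) Given $M$, the joint law of $(X^n,Z^n,W^n,O_\Lambda)$ is the product of
the law of $X^n$, the kernel from $Z^n$ to $W^n$, and a density
proportional to
\[
\exp\Big\{-\frac{\|z^n-x^n\|^2}{2N_2}
-\frac12\|o-\Lambda^{1/2}t\|^2\Big\},
\]
where $t$ has rows $x^n$ and $z^n$. The coefficient of $\sum_ix_iz_i$ in
the exponent is $1/N_2-\Lambda_{12}$, which is zero when $A$ is diagonal.
So $X^n$ and $(Z^n,W^n)$ are conditionally independent given
$(M,O_\Lambda)$. This has three consequences.

First, $\sE_{12}=0$. Second, the posterior law of $X^n$ given
$(M,W^n,O_\Lambda)$ equals that given $(M,Z^n,O_\Lambda)$. The pair
$(Z^n,O_\Lambda)$ is a Gaussian observation of $X^n$ with signal-to-noise
ratio $1/N_2+\Lambda_{11}=1/x-1/p$. Together with a), this gives
$\Psi(A)=f(x)+g(z)$, and Lemma \ref{lm:mono} gives
$f'(x)=1/x-\sE_{11}/x^2=\Delta_{11}(A)$. Third, the posterior law of $Z^n$
given $(M,W^n,O_\Lambda)$ does not change when $X^n$ is also given. Hence
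$g'(z)=1/z-\sE_{22}/z^2=\Delta_{22}(A)$.

c) If $0<z'<z-c^2/x$, then $\diag(x',z')\preceq A$ for small $x'>0$. By
Lemma \ref{lm:mono} and b), $\Delta_{22}(A)\le g'(z')$. Let
$z'\to z-c^2/x$.

d) Let $e_1,e_2$ be the unit vectors and put $B=A^{-1}-e_2e_2^\top/q$. In
the reference model, $B$ is the inverse covariance of $(X,Z)$ given
$O_\Lambda$ alone. Thus $B\succ0$, which implies $z<q$, and the
Sherman--Morrison formula gives $(B^{-1})_{11}=\chi(A)$. This identity
shows that $\chi$ is nondecreasing. Convexity is clear from the definition
of $\chi$.

The channel from $X^n$ to $O_\Lambda$ is memoryless, linear, and Gaussian,
so it is equivalent to a scalar Gaussian channel. Evaluating it in the
reference model shows that its signal-to-noise ratio is $1/\chi(A)-1/p$.
Let $\mu$ be the MMSE per letter of the actual $X^n$ given
$(M,O_\Lambda)$. If $\chi(A)\le x_*$, then $f'(\chi(A))\ge0$ by
(\ref{eq:fmono}), which says $\mu\le\chi(A)$.

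Given $(M,X^n,O_\Lambda)$, each $Z_i$ is Gaussian with a variance $\tau$,
and its mean is $\ell X_i$ plus a linear function of $O_\Lambda$. The
constants $\tau$ and $\ell$ do not depend on the law of $X^n$. The error
matrix per letter of $T$ given $(M,O_\Lambda)$ is therefore
\[
\mu\,(e_1+\ell e_2)(e_1+\ell e_2)^\top+\tau e_2e_2^\top .
\]
With $\chi(A)$ in place of $\mu$, this is the corresponding matrix
$B^{-1}$ of the reference model. Knowing $W^n$ can only reduce the error,
so $\sE(\Lambda)\preceq B^{-1}$. Finally, $A^{-1}e_1=Be_1$, and hence
\[
\Delta_{11}(A)=B_{11}-e_1^\top B\,\sE(\Lambda)\,Be_1\ge0 .
\]
\hfill$\blacksquare$

\begin{thebibliography}{99}
\bibitem{sh} C. E. Shannon, ``Communication theory of secrecy systems,''
{\it Bell Syst. Tech. J.}, vol. 28, 1949.
\bibitem{wy} A. D. Wyner, ``The wire-tap channel,'' {\it Bell Syst. Tech.
J.}, vol. 54, 1975.
\bibitem{ck} I. Csisz\'ar and J. K\"orner, ``Broadcast channels with
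confidential messages,'' {\it IEEE Trans. Inf. Theory}, vol. 24, 1978.
\bibitem{oh01} Y. Oohama, ``Coding for relay channels with confidential
messages,'' in {\it Proc. IEEE Inf. Theory Workshop}, 2001.
\bibitem{oh} Y. Oohama, ``Relay channels with confidential messages,''
arXiv:cs/0611125.
\bibitem{cg} T. M. Cover and A. El Gamal, ``Capacity theorems for the relay
channel,'' {\it IEEE Trans. Inf. Theory}, vol. 25, 1979.
\bibitem{ow} Y. Oohama and S. Watanabe, ``Capacity results for relay
channels with confidential messages,'' arXiv:1009.5829.
\bibitem{hy} X. He and A. Yener, ``Cooperation with an untrusted relay: A
secrecy perspective,'' {\it IEEE Trans. Inf. Theory}, vol. 56, 2010.
\bibitem{cki} T. M. Cover and Y.-H. Kim, ``Capacity of a class of
deterministic relay channels,'' arXiv:cs/0611053.
\bibitem{co} T. M. Cover, ``The capacity of the relay channel,'' in
{\it Open Problems in Communication and Computation}. Springer, 1987.
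\bibitem{wbo} X. Wu, L. P. Barnes, and A. \"Ozg\"ur, ``\,`The capacity of
the relay channel': Solution to Cover's problem in the Gaussian case,''
{\it IEEE Trans. Inf. Theory}, vol. 65, 2019.
\bibitem{lo} J. Liu and A. \"Ozg\"ur, ``Capacity upper bounds for the relay
channel via reverse hypercontractivity,'' {\it IEEE Trans. Inf. Theory},
vol. 66, 2020.
\bibitem{egn} A. El Gamal, A. Gohari, and C. Nair, ``A strengthened cutset
upper bound on the capacity of the relay channel and applications,''
{\it IEEE Trans. Inf. Theory}, vol. 68, 2022; arXiv:2101.11139.
\bibitem{gdy} Y. Guo, S. C. Draper, and W. Yu, ``Modulo quantization coding
for primitive relay and diamond channels with correlated noises,''
arXiv:2606.22313.
\bibitem{po} J. Ponniah, ``The capacity of the relay channel,''
arXiv:2609.15709.
\bibitem{shiu} C. H. M. Shiu, ``Counterexample to a proposed capacity
characterization of the relay channel,'' arXiv:2609.18727.
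\bibitem{gn} A. Gohari and C. Nair, ``Outer bounds for multiuser settings:
The auxiliary receiver approach,'' {\it IEEE Trans. Inf. Theory}, vol. 68,
2022.
\bibitem{wci} A. D. Wyner, ``The common information of two dependent random
variables,'' {\it IEEE Trans. Inf. Theory}, vol. 21, 1975.
\bibitem{pv} D. P. Palomar and S. Verd\'u, ``Gradient of mutual information
in linear vector Gaussian channels,'' {\it IEEE Trans. Inf. Theory},
vol. 52, 2006.
\bibitem{gwsv} D. Guo, Y. Wu, S. Shamai, and S. Verd\'u, ``Estimation in
Gaussian noise: Properties of the minimum mean-square error,'' {\it IEEE
Trans. Inf. Theory}, vol. 57, 2011.
\bibitem{bpps} R. Bustin, M. Payar\'o, D. P. Palomar, and S. Shamai, ``On
MMSE crossing properties and implications in parallel vector Gaussian
channels,'' {\it IEEE Trans. Inf. Theory}, vol. 59, 2013.
\bibitem{wz} A. D. Wyner, ``The rate-distortion function for source coding
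with side information at the decoder---II: General sources,'' {\it Inform.
Control}, vol. 38, 1978.
\bibitem{ek} A. El Gamal and Y.-H. Kim, {\it Network Information Theory}.
Cambridge Univ. Press, 2011.
\end{thebibliography}
\end{document}
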